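\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{\Large\bf On the Martin representation of positive solutions\\ of the $(p,A)$-Laplacian with a potential}
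\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all positive solutions of the equation
\[
-\Div\big(|\nabla u|_A^{p-2}A(x)\nabla u\big)+V(x)u^{p-1}=0\qquad\text{in }\Rn,
\]
where $1<p<\infty$, the measurable matrix $A$ equals the identity near infinity, and $V$ is a Morrey potential which tends to a positive constant at a short-range rate. Normalize this constant to be $p-1$, and let $\kappa=p(p-1)/2$. In the subcritical case we prove that the positive solutions are in one-to-one correspondence with the nonzero finite positive measures on the unit sphere. The correspondence is a homeomorphism and an order isomorphism, the measure $\mu$ of a solution $u$ is given by an explicit inversion formula, and
\[
u(x)\asymp\Big(\int_{\Sp^{n-1}}e^{\kappa\,\xi\cdot x}\dd\mu(\xi)\Big)^{1/\kappa}
\]
with constants independent of $u$ and $x$. Consequently, this nonlinear equation has a superposition principle and a relative Fatou theorem, and its Martin boundary is the sphere.

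\medskip
\noindent{\footnotesize\textbf{2020 Mathematics Subject Classification}: Primary 35J92; Secondary 31C35, 31C45, 35B08, 35B09.}

\smallskip
\noindent{\footnotesize\textbf{Keywords and phrases}: Criticality, Fatou theorem, Green function, Martin boundary, $p$-Laplacian, positive solutions, superposition principle}
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

The theory of positive solutions of a Schr\"odinger equation rests on two theorems. The Allegretto--Piepenbrink (AP) theorem tells us when such a solution exists. Martin's theorem \cite{Ma} tells us what the solutions are: each is an integral of minimal solutions against a unique measure on an ideal boundary. The basic example on the whole space is the equation $\Delta u=u$, whose positive solutions are precisely the functions
\begin{equation}\label{linear}
u(x)=\int_{\Sp}e^{\xi\cdot x}\dd\mu(\xi),
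\end{equation}
where $\mu$ is a nonzero finite positive measure on the unit sphere $\Sp\subset\Rn$ (see \cite{CL}). For variable potentials see \cite{Mu}, and for periodic operators see \cite{Ag}.

Now let $1<p<\infty$, write $|\zeta|_A^2=A(x)\zeta\cdot\zeta$, and consider the half-linear equation
\begin{equation}\label{eq}
Q'_{A,p,V}[u]:=-\Div\big(|\nabla u|_A^{p-2}A\nabla u\big)+V|u|^{p-2}u=0,
\end{equation}
together with its energy $Q_{A,p,V}[\varphi]=\int(|\nabla\varphi|_A^p+V|\varphi|^p)\dd x$. The AP theorem and criticality theory were extended to \eqref{eq} in \cite{PT,PR}, and to measurable $A$ and Morrey potentials by Pinchover and Psaradakis \cite{PP}; see also \cite{HPR}. A nonnegative functional is called \emph{subcritical} if it dominates $\int W|\varphi|^p\dd x$ for some nonnegative $W\not\equiv0$ in the class of admissible potentials, and \emph{critical} otherwise. In the critical case the positive solution is unique up to a factor (in \cite{PP}, under extra regularity if $p<2$).

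Much less is known about the set of positive solutions in the subcritical case. The available results concern a single boundary point carrying essentially one solution: Fuchsian singularities \cite{FP,GP,Ho}, or $p$-harmonic functions vanishing on the rest of a Lipschitz boundary \cite{LN}. Solutions of \eqref{eq} cannot be added, so there is no convex cone to which Choquet theory applies. Moreover, Wolff's counterexample to the Fatou theorem for $p$-harmonic functions \cite{Wo} shows that linear boundary theory can break down. To our knowledge, no analogue of \eqref{linear} was known for any $p\ne2$ and $n\geq2$, even when $A$ and $V$ are constant.

\medskip

The aim of this paper is to prove such a representation theorem for all $p$ and $n$. We allow the local assumptions of \cite{PP}, recalled as (H0) in \S\ref{ssec:setting}, and assume at infinity that for some $R_0\ge1$ and $C_0,\sigma>0$
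\begin{equation}\tag{H$_\infty$}
A(x)=I\quad\text{and}\quad |V(x)-(p-1)|\le C_0|x|^{-1-\sigma}\qquad\text{for }|x|\ge R_0 .
\end{equation}
Any other positive limit of $V$ reduces to this one by a dilation. The normalization is chosen so that the exponentials $e^{\xi\cdot x}$, $\xi\in\Sp$, solve the \emph{model equation} $\Delta_pu=(p-1)u^{p-1}$. The whole theory is governed by the exponent
\[
\kappa:=\frac{p(p-1)}2 .
\]
Let $\C$ be the set of positive solutions of \eqref{eq} in $\Rn$, with the topology of locally uniform convergence. Let $\M$ be the set of nonzero finite positive measures on $\Sp$, with the weak$^*$ topology. For $\mu\in\M$ put
\[
h_\mu(x):=\int_\Sp e^{\kappa\,\xi\cdot x}\dd\mu(\xi).
\]
For a positive continuous function $u$ on $\Rn$ we define measures $\mu_r[u]$ on $\Sp$, and the \emph{trace} of $u$, by
\begin{equation}\label{trace}
\dd\mu_r[u](\xi):=\Big(\frac{\kappa r}{2\pi}\Big)^{\frac{n-1}2}e^{-\kappa r}u(r\xi)^\kappa\dd\xi,\qquad \Tr u:=\lim_{r\to\infty}\mu_r[u],
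\end{equation}
whenever the weak$^*$ limit exists. By Laplace's method, $\Tr e^{\xi\cdot x}=\delta_\xi$.

\begin{main}
Let $n\ge2$ and $1<p<\infty$. Suppose that $A$ and $V$ satisfy {\rm(H0)} and {\rm(H$_\infty$)}, and that $Q_{A,p,V}$ is nonnegative in $\Rn$. Then every $u\in\C$ has a trace. If $Q_{A,p,V}$ is critical, then $\C$ consists of the multiples of one function, whose trace is zero. If $Q_{A,p,V}$ is subcritical, then the following assertions hold.
\begin{enumerate}
\item The map $\Tr$ is a homeomorphism of $\C$ onto $\M$. We denote its inverse by $\mu\mapsto u_\mu$.
\item $u_\mu\le u_\nu$ in $\Rn$ if and only if $\mu\le\nu$.
\item There is a constant $C$, depending only on the operator, such that
\[
C^{-1}h_\mu(x)\le u_\mu(x)^\kappa\le C\,h_\mu(x)\qquad\text{for all }\mu\in\M,\ x\in\Rn.
\]
\item If $\xi\in\supp\mu$, then $u_\mu(t\xi)^\kappa/h_\mu(t\xi)\to1$ as $t\to\infty$. For $\mu,\nu\in\M$,
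\[
\lim_{t\to\infty}\frac{u_\nu(t\xi)}{u_\mu(t\xi)}=\Big(\frac{\dd\nu}{\dd\mu}(\xi)\Big)^{1/\kappa}\qquad\text{for $\mu$-a.e. }\xi\in\Sp,
\]
where $\dd\nu/\dd\mu$ is the density of the absolutely continuous part of $\nu$.
\item Let $G_y$ be a positive solution in $\Rn\setminus\{y\}$ of minimal growth at infinity. If $|y|\to\infty$ and $y/|y|\to\xi$, then $G_y/G_y(0)\to u_{\delta_\xi}/u_{\delta_\xi}(0)$ locally uniformly.
\end{enumerate}
\end{main}

Call $u\in\C$ \emph{minimal} if every $v\in\C$ with $v\le u$ is a multiple of $u$. Since $\Tr(cu)=c^\kappa\Tr u$, assertions 1--3 immediately give the following.

\begin{corollary}[Superposition principle]\label{cor:super}
In the subcritical case:
\begin{itemize}
\item[(i)] The minimal solutions are exactly the multiples of $u_{\delta_\xi}$, $\xi\in\Sp$. For the model equation they are the multiples of $e^{\xi\cdot x}$.
\item[(ii)] If $u_j\in\C$ and $\sum_ju_j(0)^\kappa<\infty$, then the solution with trace $\sum_j\Tr u_j$ is comparable in $\Rn$ to $\big(\sum_ju_j^\kappa\big)^{1/\kappa}$, with constants depending only on the operator.
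\item[(iii)] Any two positive solutions have a least upper bound in $\C$. They have a common lower bound in $\C$ if and only if their traces are not mutually singular.
\end{itemize}
\end{corollary}

\begin{remark}
For $p=2$ we have $\kappa=1$, and $u_\mu=h_\mu$ for the model equation. For $p\ne2$ the function $h_\mu^{1/\kappa}$ is in general not a solution. Nevertheless, no other exponent can replace $\kappa$. Indeed, if $\mu$ is the uniform measure, then assertion 3 gives $u_\mu\asymp e^{|x|}|x|^{-(n-1)/(2\kappa)}$ at infinity. If also $u_\mu^\theta\asymp\int e^{\theta\xi\cdot x}\dd\nu$ for some $\theta>0$ and $\nu\in\M$, then averaging over spheres forces $\theta=\kappa$. The same power of $|x|$ is known from the decay of radial ground states \cite{LZ}.
\end{remark}

Let us explain where $\kappa$ comes from. The function $U=\log u$ solves a viscous Hamilton--Jacobi equation. For the model equation, $\nabla U$ is close to $x/|x|$ on the part of a large sphere that matters. There the equation agrees to leading order with $\Delta U+\kappa|\nabla U|^2=\kappa$, which is linearized by the Hopf--Cole substitution $e^{\kappa U}$ \cite{Hopf}. The difficulty is that an arbitrary solution has many transition layers, on all scales, in which this approximation is false. We control all of them at once by an approximate conservation law, whose error is cubic in $\nabla U-x/|x|$ (see \eqref{divJ}). A second difficulty is that the strong comparison principle is not available at critical points, and our uniqueness proofs are arranged to avoid it there. The method uses the translation invariance of the equation at infinity; we make no claim for periodic coefficients or for $p$-harmonic functions in a ball.

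\medskip

The paper is organized as follows. In \S\ref{sec:prelim} we fix the setting and list the known facts that we use. In \S\ref{sec:model} we treat the model equation: gradient estimates in \S\ref{ssec:grad}, the trace in \S\ref{ssec:trace}, uniqueness in \S\ref{ssec:comp}, and existence in \S\ref{ssec:exist}. In \S\ref{sec:pert} we show that all subcritical operators of our class have isomorphic sets of positive solutions. The proof of the Main Theorem is completed in \S\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Setting and notation}\label{ssec:setting}

Our local hypothesis is
\begin{itemize}
\item[(H0)] $A\in L^\infty_{\rm loc}(\Rn;\R^{n\times n})$ is symmetric and locally uniformly positive definite, and $V$ belongs to the Morrey space $M^q_{\rm loc}(p;\Rn)$ of \cite[Definition 2.3]{PP}.
\end{itemize}
The condition on $V$ means that, locally uniformly in $y$ and for small $r$, the integral $\int_{B_r(y)}|V|$ is $O(r^{n-n/q})$ with $q>n/p$ if $p<n$, is $O(|\log r|^{-q(n-1)/n})$ with $q>n$ if $p=n$, and is finite if $p>n$. Solutions, subsolutions and supersolutions are weak ones. We write
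\[
B_r:=B_r(0),\qquad \hat x:=x/|x|,\qquad \A(P):=|P|^{p-2}P,\qquad p':=p/(p-1),
\]
and $f\asymp g$ if $f/g$ lies between two positive constants. The letters $c,C$ denote positive constants that may change at each occurrence.

\subsection{Known results}\label{ssec:known}

Assume (H0). We use the following facts.
\begin{itemize}
\item[(F1)] Nonnegative solutions satisfy local Harnack and H\"older estimates. Positive solutions in balls exhausting $\Rn$, whose values at the origin stay between two positive constants, subconverge locally uniformly to an element of $\C$ \cite[Theorem 2.7, Proposition 2.11]{PP}.
\item[(F2)] $Q_{A,p,V}\ge0$ if and only if there is a positive supersolution, if and only if $\C\neq\emptyset$ \cite[Theorem 4.3]{PP}. In this case the Dirichlet problem in a ball, with positive data in $W^{1,p}\cap C$, has a positive solution continuous up to the boundary. (Apply \cite[Proposition 5.2]{PP} with the subsolution $0$ and a large multiple of an element of $\C$.)
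\item[(F3)] In a bounded domain where $V\ge0$, a subsolution which lies below a supersolution on the boundary lies below it everywhere \cite[Lemma 5.1]{PP}. In such a domain, adding a positive constant to a supersolution gives a supersolution, and subtracting one from a subsolution gives a subsolution.
\item[(F4)] If $A=I$ and $V$ is bounded in $B_1(y)$, and $u$ is a positive solution there, then $\nabla\log u$ is bounded in a H\"older norm on $B_{1/2}(y)$, in terms of $n$, $p$ and $\sup|V|$ only. This follows from (F1) and \cite{DB,To}. If $V$ is constant, $u$ is smooth where $\nabla u\ne0$.
\item[(F5)] (Picone's identity \cite{AH}.) If $u\in\C$, and $\varphi\in W^{1,p}$ is nonnegative, bounded and compactly supported, then $Q_{A,p,V}[\varphi]=\int L(\varphi,u)\dd x$, where
\[
L(\varphi,u):=|\nabla\varphi|_A^p+(p-1)\frac{\varphi^p}{u^p}|\nabla u|_A^p-p\frac{\varphi^{p-1}}{u^{p-1}}|\nabla u|_A^{p-2}A\nabla u\cdot\nabla\varphi\ \ge0,
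\]
and $L(\varphi,u)$ vanishes only where $\nabla(\varphi/u)=0$.
\item[(F6)] A nonconstant $p$-subharmonic function in a ball, of class $C^1$ on its closure, attains its maximum only on the boundary, and its gradient is nonzero at a maximum point \cite{Va}.
\end{itemize}
Finally, in a region where $A=I$, a positive function $u=e^U$ is a solution if and only if
\begin{equation}\label{logeq}
\Div\A(\nabla U)+(p-1)|\nabla U|^p=V .
\end{equation}
Supersolutions correspond to the sign $\le$, and subsolutions to the sign $\ge$.

\section{The model equation}\label{sec:model}

In this section $A=I$ and $V=p-1$, and constants depend only on $n$ and $p$ unless stated otherwise. Let $\C_0$ be the set of positive solutions in $\Rn$, and $\U:=\{\log u:u\in\C_0\}$. Thus $U\in\U$ means that
\begin{equation}\label{HJ}
\Div\A(\nabla U)+H(\nabla U)=0\quad\text{in }\Rn,\qquad H(P):=(p-1)(|P|^p-1).
\end{equation}
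The set $\U$ is invariant under translations and under addition of constants. By (F4), the gradients of its elements are uniformly bounded and uniformly H\"older continuous, and $\{U\in\U:U(0)=0\}$ is compact in $C^1_{\rm loc}$.

Near a point where $P:=\nabla U\ne0$, equation \eqref{HJ} reads $a_{ij}(P)U_{ij}+H(P)=0$. Here the matrix $a_{ij}:=\partial_j\A_i$ has the eigenvalues $|P|^{p-2}$ and $(p-1)|P|^{p-2}$. The linearized operator
\[
\LL:=a_{ij}(P)\partial_{ij}+b_l\partial_l,\qquad b_l:=(\partial_la_{ij})(P)U_{ij}+(\partial_lH)(P),
\]
satisfies
\begin{equation}\label{Bochner}
\LL(\partial_kU)=0,\qquad \LL|\nabla U|^2=2a_{ij}U_{ik}U_{jk}\ge c|P|^{p-2}|D^2U|^2 .
\end{equation}

\subsection{Gradient estimates}\label{ssec:grad}

The first lemma is standard; compare the sharp gradient estimates in \cite{SW}.

\begin{lemma}\label{lem:grad}
Let $U\in\U$.
\begin{itemize}
\item[(i)] If $|\nabla U|$ has a positive local maximum at $x$, then $|\nabla U(x)|=1$.
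\item[(ii)] $|\nabla U|\le1$ in $\Rn$. In particular, $U$ is $p$-subharmonic.
\item[(iii)] If $|\nabla U(x)|=1$ for some $x$, then $U$ is affine.
\end{itemize}
\end{lemma}

\begin{proof}
In (i), \eqref{Bochner} gives $D^2U(x)=0$, and so $H(\nabla U(x))=0$. The supremum of $|\nabla U(x)|$ over all $U\in\U$ and $x\in\Rn$ is attained, by compactness and translation invariance. Hence (ii) follows from (i). For (iii), put $e=\nabla U(x)$. The function $1-e\cdot\nabla U$ is nonnegative, and it is annihilated by $\LL$ near each of its zeros. By the strong maximum principle its zero set is open, and so it is all of $\Rn$.
\end{proof}

Next we show that if $U$ increases at almost the maximal rate along a long segment, then at the endpoint its gradient is close to the direction of the segment. We use Bernstein's method, with an auxiliary function that cannot attain its maximum at a critical point of $U$.

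\begin{lemma}\label{lem:align}
There is $\alpha\in(0,1)$ such that, if $U\in\U$, $r=|x|\ge1$ and $U(x)-U(0)\ge r-r^{1/8}$, then
\[
|\nabla U(x)-\hat x|\le Cr^{-\alpha}.
\]
\end{lemma}

\begin{proof}
We may assume that $r$ is large. Put $e=\hat x$, move $x$ to the origin, and normalize $U(0)=0$. Then $U(-re)\le-r+r^{1/8}$, and Lemma~\ref{lem:grad} gives
\[
U(z)\le U(-re)+|z+re|\le e\cdot z+r^{1/8}+\frac{|z|^2}{2r}.
\]
Fix $y$ with $|y|\le r^{1/8}$. Since $U(y)-e\cdot y\ge-2r^{1/8}$, we have
\[
w(z):=U(z)-U(y)-e\cdot(z-y)\le5r^{1/8}\qquad\text{for }|z-y|\le\sqrt r .
\]
Set $\e=r^{-1/4}$ and $\delta=r^{-1/(8p+56)}$. Then $\e w\le\delta$ in this ball.

\smallskip
\emph{Step 1: the direction of the gradient.} Let $\zeta$ be a unit vector with $\zeta\cdot e\le0$. We claim that $\zeta\cdot\nabla U(y)<3\delta$. Suppose not, and consider in $\overline B_{\sqrt r}(y)$ the function
\[
\Gamma(z):=\zeta\cdot\nabla U(z)+\delta|\nabla U(z)|^2+\e w(z)-\frac{4|z-y|^2}{r}.
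\]
We have $\Gamma(y)\ge3\delta$, while $\Gamma<0$ on the boundary. So $\Gamma$ has an interior maximum point, at which $P=\nabla U$ satisfies $\zeta\cdot P\ge\delta$. It follows that $\delta\le|P|\le1$ and $|P-e|\ge\delta$. In particular, $U$ is smooth near this point, and $\LL\Gamma\le0$ there. Moreover, at this point
\[
(a_{ij})\ge c\,\delta^pI,\qquad |a_{ij}|+|\partial_la_{ij}|\le C\delta^{-2},\qquad |b|\le C\delta^{-2}|D^2U|+C .
\]
Using the equation, $H(e)=0$, and the strict convexity of $H$, we obtain
\[
\LL w=\big[H(e)-H(P)-\nabla H(P)\cdot(e-P)\big]+(P-e)_l\,(\partial_la_{ij})U_{ij}\ge c\,\delta^2-C\delta^{-2}|D^2U| .
\]
Since $|z-y|/r\le\e^2$, this inequality and \eqref{Bochner} yield
\[
0\ge\LL\Gamma\ge c\,\delta^{p+1}|D^2U|^2+c\,\e\delta^2-C\delta^{-2}\big(\e|D^2U|+\e^2\big)\ge c\,\e\delta^2-C\e^2\delta^{-p-5}.
\]
Thus $r^{-1/8}=\delta^{p+7}\le Cr^{-1/4}$, which is false for large $r$. The claim follows.

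The claim says that $P=\nabla U(y)$ is within distance $3\delta$ of the ray $\R_+e$. Hence $\big|P-|P|e\big|\le6\delta$, and
\begin{equation}\label{Ae}
|\A(\nabla U)-e|\le(1-|\nabla U|^p)+C\delta_1\quad\text{in }B_{r^{1/8}},\qquad \delta_1:=\delta^{\min\{1,p-1\}}.
\end{equation}

\emph{Step 2: the length of the gradient.} Test \eqref{HJ} with $\varphi(z)=(e^{-\tau|z|}-e^{-\tau r^{1/8}})^+$, where $\tau=(p-1)/2$. By \eqref{Ae},
\[
(p-1)\int(1-|\nabla U|^p)\varphi=-\int\big(\A(\nabla U)-e\big)\cdot\nabla\varphi\le\tau\int(1-|\nabla U|^p)\varphi+C\delta_1+Cr^{n/8}e^{-\tau r^{1/8}}.
\]
Therefore $\int_{B_1}(1-|\nabla U|^p)\le C\delta_1$. Since $\nabla U$ is uniformly H\"older continuous, $1-|\nabla U(0)|$ is bounded by a constant times a positive power of $\delta_1$. Together with Step 1, this proves the lemma.
\end{proof}

\subsection{An approximate conservation law and the trace}\label{ssec:trace}

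\begin{proposition}\label{prop:trace}
Every $u\in\C_0$ has a trace $\mu\in\M$, and the map $\Tr:\C_0\to\M$ is continuous. Moreover, for every $x\in\Rn$,
\begin{equation}\label{cov}
\Tr\big(u(x+\cdot)\big)=e^{\kappa\,\xi\cdot x}\dd\mu(\xi)\qquad\text{and}\qquad C^{-1}h_\mu(x)\le u(x)^\kappa\le Ch_\mu(x).
\end{equation}
\end{proposition}

\begin{proof}
Normalize $u(0)=1$, and write $U=\log u$, $P=\nabla U$, $r=|x|$, $\mu_r=\mu_r[u]$. Put
\[
\rho:=\Big(\frac{\kappa}{2\pi r}\Big)^{\frac{n-1}2}e^{\kappa(U-r)},\qquad M(r):=\int_{\partial B_r}\rho=\mu_r(\Sp),\qquad d:=1-\hat x\cdot P .
\]
By Lemma~\ref{lem:grad} we have $|P-\hat x|^2\le2d$, and in particular $d\ge0$. Differentiating $M$ gives
\begin{equation}\label{Mprime}
\kappa\int_{\partial B_r}\rho\,d=\frac{n-1}{2r}M(r)-M'(r).
\end{equation}

\emph{Step 1: crude bounds.} We claim that
\begin{equation}\label{crude}
c\,r^{-C}\le M(r)\le Cr^{(n-1)/2}\qquad\text{for }r\ge1.
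\end{equation}
The upper bound follows from $U\le r$. For the lower bound, let $\Psi$ be the radial function with $\Psi(0)=0$ and $\Psi'(r)^{p-1}=r/(r+\beta)$, where $\beta=n/(p-1)$. Then
\[
\Div\A(\nabla\Psi)\le\frac n{r+\beta}=(p-1)(1-\Psi'^{\,p-1})\le-H(\nabla\Psi),
\]
so $e^\Psi$ is a supersolution. By (F3), $\max_{\partial B_r}U\ge\Psi(r)\ge r-C\log(2+r)$. Since $U$ is $1$-Lipschitz, \eqref{crude} follows.

\smallskip
\emph{Step 2: the conservation law.} Consider the vector field
\[
J:=\tfrac12\rho\,\big(\hat x+\A(P)\big).
\]
Using $\nabla\log\rho=\kappa(P-\hat x)-\frac{n-1}{2r}\hat x$ and \eqref{HJ}, we find
\[
\frac{2\Div J}{\rho}=\kappa(P-\hat x)\cdot\big(\A(P)+\A(\hat x)\big)-(p-1)(|P|^p-1)+\frac{n-1}{2r}\big(1-\hat x\cdot\A(P)\big).
\]
Now $\A$ is the gradient of $|P|^p/p$. The trapezoidal rule on the segment from $\hat x$ to $P$ gives
\[
(P-\hat x)\cdot\big(\A(P)+\A(\hat x)\big)=\frac2p(|P|^p-1)+O(|P-\hat x|^3)
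\]
for $|P-\hat x|\le1/2$. For the remaining $|P|\le1$ this estimate is trivial. Since $2\kappa/p=p-1$, the main terms cancel, and
\begin{equation}\label{divJ}
|\Div J|\le C\rho\,|P-\hat x|\,\Big(d+\frac1r\Big),\qquad |J-\rho\hat x|\le C\rho\,|P-\hat x| .
\end{equation}

\emph{Step 3: integration.} Let $\varphi\in C^1(\Sp)$ have norm at most one, and put $N(r):=\int_{\partial B_r}\varphi(\hat x)\,J\cdot\hat x$. On the part of $\partial B_r$ where $U\ge r-r^{1/8}$, Lemma~\ref{lem:align} gives $|P-\hat x|\le Cr^{-\alpha}$. On the rest of $\partial B_r$ the integral of $\rho$ is at most $Ce^{-cr^{1/8}}$. The gradient of $\varphi(\hat x)$ is orthogonal to $\hat x$ and is $O(1/r)$. Hence \eqref{divJ} and the divergence theorem give, for $r\ge1$,
\begin{align*}
\Big|N(r)-\int\varphi\dd\mu_r\Big|&\le Cr^{-\alpha}M(r)+Ce^{-cr^{1/8}},\\
|N'(r)|&\le Cr^{-\alpha}\Big(\int_{\partial B_r}\rho\,d+\frac{M(r)}r\Big)+Ce^{-cr^{1/8}} .
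\end{align*}
Insert \eqref{Mprime}, and note that $\int_r^Rt^{-\alpha}(-M'(t))\dd t\le r^{-\alpha}M(r)$ by an integration by parts. Use the lower bound in \eqref{crude} to absorb the exponential terms. We arrive at
\begin{equation}\label{cauchy}
\Big|\int\varphi\dd\mu_R-\int\varphi\dd\mu_r\Big|\le Cr^{-\alpha}\max_{[r,R]}M\qquad\text{for }1\le r\le R .
\end{equation}
Take $\varphi=1$, and fix $r_1=r_1(n,p)$ such that $Cr_1^{-\alpha}\le1/4$. Then $\max_{[r_1,R]}M\le2M(r_1)$, and therefore
\[
\tfrac12M(r_1)\le M(R)\le2M(r_1)\qquad\text{for all }R\ge r_1 .
\]
By \eqref{crude}, $M$ stays between two positive constants on $[r_1,\infty)$. Now \eqref{cauchy} shows that $\mu_r$ converges to a measure $\mu$, with
\begin{equation}\label{mass}
\mu(\Sp)\asymp u(0)^\kappa .
\end{equation}
For each $\varphi\in C^1(\Sp)$ the convergence is uniform over all normalized $u$. Hence $\Tr$ is continuous.

\smallskip
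\emph{Step 4: change of center.} Fix $x$, and let $\rho_x$ be defined like $\rho$, with the distance to $x$ in place of $r$. Averaging over radii, we see that the integral of $\varphi$ against $\Tr(u(x+\cdot))$ equals
\[
\lim_{R\to\infty}\frac1R\int_{R<|y-x|<2R}\rho_x(y)\,\varphi\Big(\frac{y-x}{|y-x|}\Big)\dd y .
\]
We have $\rho_x(y)=\rho(y)e^{\kappa\,\hat y\cdot x}(1+O(1/|y|))$. Since $M$ is bounded, replacing the annulus by $\{R<|y|<2R\}$ changes the expression by $O(1/R)$. This proves the first formula in \eqref{cov}. The second is \eqref{mass} applied to $u(x+\cdot)$.
\end{proof}

\subsection{The trace determines the solution}\label{ssec:comp}

To keep contact points away from critical points, we compare one solution with the supremum of the other over small balls. This device is familiar from free boundary problems \cite{Ca}.

\begin{theorem}\label{thm:order}
If $u_1,u_2\in\C_0$ and $\Tr u_1\le\Tr u_2$, then $u_1\le u_2$.
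\end{theorem}

\begin{proof}
Let $\mathcal P$ be the set of all pairs $(U_1,U_2)\in\U\times\U$ with $\Tr e^{U_1}\le\Tr e^{U_2}$. By Proposition~\ref{prop:trace}, $\mathcal P$ is closed under locally uniform convergence, and is invariant under translating both functions or adding the same constant to both. By the same proposition, $U_1\le U_2+C$ on $\mathcal P$. Fix $\e>0$ and set
\[
m:=\sup\big\{U_1(x)-U_2(y):\ (U_1,U_2)\in\mathcal P,\ |x-y|\le\e\big\}<\infty .
\]
It suffices to prove that $m\le\e$.

We may normalize $y=0$ and $U_2(0)=0$. Then, by compactness, the supremum is attained and the normalized maximizers form a compact set. Among all maximizers $(U_1,U_2,x,y)$, choose one for which $|\nabla U_1(x)|$ is largest.

The point $x$ maximizes $U_1$ over $\overline B_\e(y)$. The function $U_1$ is $p$-subharmonic, and by \eqref{HJ} it is not constant on any ball. Hence $\nabla U_1(x)\ne0$ by (F6). Put $h=x-y$. The function $z\mapsto U_1(z+h)-U_2(z)$ attains its maximum at $y$, so $\nabla U_2(y)=\nabla U_1(x)\neq0$. Near $y$ this difference therefore solves a linear elliptic equation with smooth coefficients and no zero-order term. By the strong maximum principle it is constant near $y$.

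Consequently, $(U_1,U_2,z+h,z)$ is a maximizer for every $z$ near $y$. By our choice, $|\nabla U_1|$ has a local maximum at $x$. Lemma~\ref{lem:grad} now shows that $e:=\nabla U_1(x)=\nabla U_2(y)$ is a unit vector and that $U_i(z)=e\cdot z+c_i$. The two traces are $e^{\kappa c_i}\delta_e$, so $c_1\le c_2$. Thus $m=e\cdot h+c_1-c_2\le\e$.
\end{proof}

\subsection{Solutions with a prescribed trace}\label{ssec:exist}

\begin{proposition}\label{prop:exist}
Every $\mu\in\M$ is the trace of some $u\in\C_0$.
\end{proposition}

\begin{proof}
By \eqref{mass}, compactness and the continuity of the trace, the set $\Tr\C_0$ is closed in $\M$. So it suffices to treat $\mu=\sum_{i=1}^Ne^{\kappa c_i}\delta_{\xi_i}$, with $N\ge2$ distinct points $\xi_i$. Put
\[
\ell_i(x):=\xi_i\cdot x+c_i,\qquad \ell:=\max_i\ell_i,\qquad \Phi:=\frac1\theta\log\sum_ie^{\theta\ell_i},\qquad k(y):=\frac{\tau^{p'-1}}{p'}|y|^{p'},
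\]
where $\theta,\tau>0$ are small constants. The function $\Phi$ is smooth and convex, and
\[
|\nabla\Phi|<1,\qquad \Delta\Phi=\theta(1-|\nabla\Phi|^2),\qquad \A(\nabla k(y))=\tau y,\qquad \Delta_pk=n\tau .
\]
For $p<2$ the function $\Phi$ need not be a supersolution near its critical points. As in \cite{JJ}, we correct this by an infimal convolution, and set
\[
\overline U(x):=\min_{y\in\Rn}\big[\Phi(x-y)+k(y)\big]+\frac1{p\tau}.
\]
Since $\min_y[k(y)-\xi_i\cdot y]=-1/(p\tau)$ and $\Phi\geq\ell_i$, we have $\overline U\ge\ell$. The choices $y=0$ and $y=\xi_i/\tau$ give
\begin{equation}\label{barU}
\overline U\le\ell+C(N,\theta,\tau),\qquad \overline U(x)-\ell_i(x)\le(\Phi-\ell_i)(x-\xi_i/\tau).
\end{equation}

Let $e^{U_R}$ solve the model equation in $B_R$ with boundary values $e^\ell$. By (F3), $U_R\ge\ell$. We claim that $U_R\le\overline U$. If not, then $U_R-\overline U$ has an interior maximum point $x$. Let $y$ attain the minimum defining $\overline U(x)$. Then both $U_R-\Phi(\cdot-y)$ and $U_R-k(\cdot-x+y)$ have a maximum at $x$, and
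\[
P:=\nabla U_R(x)=\nabla\Phi(x-y)=\nabla k(y).
\]
There are three cases.
\begin{itemize}
\item If $1/2\le|P|<1$, then $U_R$ is smooth near $x$, and comparing Hessians with $\Phi$ gives $(p-1)(1-|P|^p)\le C\theta(1-|P|^2)$. This is false for small $\theta$.
\item If $0<|P|<1/2$, then comparing Hessians with $k$ gives $(p-1)(1-2^{-p})\le n\tau$. This is false for small $\tau$.
\item If $P=0$, then $y=0$ and $U_R\le U_R(x)+k(\cdot-x)$. For small $\tau$ we have $\Delta_pU_R\ge(p-1)/2>\Delta_p(2k)$ in a small ball centered at $x$. By the comparison principle for $\Delta_p$, the maximum of $U_R-2k(\cdot-x)$ on the boundary of this ball is at least $U_R(x)$. This contradicts the preceding inequality.
\end{itemize}
The claim follows. Letting $R\to\infty$ along a subsequence, we get $U\in\U$ with $\ell\le U\le\overline U$.

By \eqref{barU}, $U-\ell_i\to0$ as $x\to\infty$ in a sufficiently narrow cone around $\xi_i$. Outside these cones, $U(x)\le(1-c)|x|+C$, with constants depending on $\mu$. Hence $\Tr e^U=\sum_ie^{\kappa c_i}\delta_{\xi_i}$.
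\end{proof}

\begin{corollary}\label{cor:model}
Assertions 1--3 of the Main Theorem hold for the model equation, and so does the first statement of assertion 4.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:order} and Proposition~\ref{prop:exist}, $\Tr$ is a bijection. It is continuous, and its inverse is continuous by \eqref{mass} and compactness. Assertion 2 follows from Theorem~\ref{thm:order} and the definition \eqref{trace}. Assertion 3 is contained in \eqref{cov}.

Let $\xi\in\supp\mu$. By \eqref{cov}, the solution $u_\mu(t\xi+\cdot)/h_\mu(t\xi)^{1/\kappa}$ has the trace $e^{\kappa t\,\xi\cdot\eta}\dd\mu(\eta)/h_\mu(t\xi)$. This probability measure tends to $\delta_\xi$ as $t\to\infty$. Hence the solution tends to $e^{\xi\cdot x}$, and it remains to evaluate at $x=0$.
\end{proof}

\section{Short-range perturbations}\label{sec:pert}

In this section all operators satisfy (H0) and (H$_\infty$) and have nonnegative energy. Constants may depend on the operators. We increase $R_0$ so that $V\ge(p-1)/2$ for $|x|\ge R_0$. By (F4), $|\nabla\log u|\le C$ in $\{|x|\ge R_0+1\}$, uniformly for $u\in\C$.

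\subsection{Criticality and a comparison principle}

\begin{lemma}\label{lem:dich}
If some $\phi\in\C$ is bounded, then $Q_{A,p,V}$ is critical and $\C=\{c\phi:c>0\}$. If some $u\in\C$ is unbounded, then $Q_{A,p,V}$ is subcritical. In particular, in the subcritical case every positive solution is unbounded.
\end{lemma}

\begin{proof}
Let $\phi\in\C$ be bounded. Test the equation with $\chi^p\phi$, where $\chi$ is a cutoff function supported in $\{|x|>R_0\}$. This gives $\int\chi^p\phi^p\le C\int|\nabla\chi|^p\phi^p$. Applying this inequality on $n+1$ nested annuli of size $R$, we see that $\int_{B_{2R}\setminus B_R}\phi^p\to0$ as $R\to\infty$. Let $\chi_R$ be a standard cutoff function which equals $1$ in $B_R$ and is supported in $B_{2R}$. By (F5),
\[
Q_{A,p,V}[\chi_R\phi]=\int L(\chi_R\phi,\phi)\le C\int_{B_{2R}\setminus B_R}\phi^p\longrightarrow0 .
\]
So the functional is critical. For any $u\in\C$ we also have $\int_{B_R}L(\phi,u)\le Q_{A,p,V}[\chi_R\phi]\to0$, and hence $\phi/u$ is constant.

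Now let $u\in\C$ be unbounded. Take $t>\max_{\overline B_{R_0}}u$, and put $W=V\mathbf 1_{\{u>t\}}$. This weight is bounded, nonnegative and nonzero. Test the equation with $\varphi\min\{1,(t-u)^+/\e\}$, where $\varphi\ge0$, and let $\e\to0$. We find that $\min\{u,t\}$ is a positive supersolution for the potential $V-W$. By (F2), $Q_{A,p,V-W}\ge0$.
\end{proof}

\begin{definition}
For positive functions $u,v$ on $\Rn$ we write $u\preceq v$ if for every $\e>0$ there is $C_\e$ such that $u\le(1+\e)v+C_\e$. We write $u\sim v$ if $u\preceq v$ and $v\preceq u$.
\end{definition}

Both relations are transitive. If $u\sim v$ and $u$ has a trace, then $v$ has the same trace, because constants do not contribute to \eqref{trace}.

The relation $u\preceq v$ gives no direct information where $u$ and $v$ are small. For solutions of the same equation we recover this information from the inequality of D\'iaz and Sa\'a \cite{DS} (cf.\ \cite[Lemma 3.3]{PP}).

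\begin{lemma}\label{lem:comp}
If $u,v\in\C$, $v$ is unbounded and $u\preceq v$, then $u\le v$.
\end{lemma}

\begin{proof}
Put $w=\log(u/v)$, $P_1=\nabla\log u$, $P_2=\nabla\log v$, and
\[
X:=|P_1|_A^{p-2}AP_1-|P_2|_A^{p-2}AP_2,\qquad D:=X\cdot\nabla w\ge0 .
\]
Since $u\preceq v$, the function $u$ is bounded on $\{w>a\}$ for each $a>0$. The two equations and Young's inequality give, in the weak sense,
\[
\Div(u^pX)=u^p\big(|P_1|_A^p+(p-1)|P_2|_A^p-p|P_2|_A^{p-2}AP_2\cdot P_1\big)\ge0 .
\]
Hence, for a cutoff function $\chi\geq0$ and a nondecreasing Lipschitz function $\psi\geq0$,
\begin{equation}\label{I}
\int\chi u^p\psi'(w)D\le\int|\nabla\chi|\,u^p\psi(w)|X| .
\end{equation}
In $\{|x|>R_0+1\}$ the vectors $P_1,P_2,X$ are bounded, and there
\[
\Div\big(u^p\A(P_1)\big)=u^p(V+|P_1|^p)\ge cu^p,\qquad |P_1|^{p-1}|\nabla w|\le CD^{1/2}.
\]
The last inequality follows from $D\ge c(|P_1|+|P_2|)^{p-2}|\nabla w|^2$. So if $\chi$ is supported in this region, then
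\begin{equation}\label{II}
\int\chi u^p\psi(w)\le C\int|\nabla\chi|\,u^p\psi(w)+C\int\chi u^p\psi'(w)D^{1/2}.
\end{equation}

Write $E(a,\omega)=\int_{\omega\cap\{w>a\}}u^p$. Let $0<a<b$. Let $\omega'\subset\omega$ be annuli contained in $\{R/2<|x|<3R\}$, with $\omega'$ at distance at least $cR$ from $\partial\omega$, and let $R$ be large. Choose $\psi=0$ on $(-\infty,a]$ and $\psi=1$ on $[b,\infty)$. Then \eqref{I}, \eqref{II} and the Cauchy--Schwarz inequality give
\[
E(b,\omega')\le C(a,b)R^{-1/2}E(a,\omega).
\]
Fix $\e>0$. We have $E(\e/2,B_{3R})\le CR^n$. Apply the last inequality $2n$ times, with levels increasing from $\e/2$ to $\e$ and annuli shrinking to $B_{2R}\setminus B_R$. It follows that $E(\e,B_{2R}\setminus B_R)$ is bounded as $R\to\infty$.

Finally, use \eqref{I} with $\chi=\chi_R$ and $\psi(s)=\arctan(s-\e)^+$. The right-hand side is $O(1/R)$. Thus $D=0$, and so $\nabla w=0$, a.e.\ in $\{w>\e\}$. Hence $(w-\e)^+$ is constant. If this constant were positive, then $u$ and $v$ would be bounded. Therefore $w\le\e$.
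\end{proof}

\subsection{Transfer of solutions between operators}

\begin{lemma}\label{lem:barrier}
Let $V_1,V_2$ satisfy the bound in {\rm(H$_\infty$)}, and let $K>0$. There are $R_1>R_0+1$ and increasing continuous functions $G_\pm$ on $(0,\infty)$, with
\[
C^{-1}s\le G_-(s)\le s\le G_+(s)\le Cs,\qquad \lim_{s\to\infty}G_\pm(s)/s=1,
\]
which have the following property. Let $u$ be a positive solution of $Q'_{I,p,V_1}[u]=0$ in an open subset of $\{|x|>R_1\}$, and suppose that $|\log u|\le K|x|$ there. Then, in the same set, $G_+(u)$ is a supersolution and $G_-(u)$ is a subsolution for $Q'_{I,p,V_2}$.
\end{lemma}

\begin{proof}
Put $U=\log u$, and define
\[
\eta(t):=C_1(R_1+|t|)^{-1-\sigma},\qquad g_\pm(t):=t\pm\int_t^\infty\eta,\qquad G_\pm(s):=e^{g_\pm(\log s)} .
\]
The bounds on $G_\pm$ hold because $\eta$ is integrable on $\R$. Since $|x|\ge(R_1+|U|)/(1+K)$, we have $|V_1-V_2|\le C_2C_1^{-1}\eta(U)$, where $C_2$ is independent of $C_1$ and $R_1$. We choose first $C_1$ large, and then $R_1$ so large that $\eta\le1/2$, $|\eta'|\le\eta/2$, and $V_1,V_2\ge(p-1)/2$ outside $B_{R_1}$. By \eqref{logeq}, for $g=g_\pm$,
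\[
\Div\A(\nabla g(U))+(p-1)|\nabla g(U)|^p=g'(U)^{p-1}\Big[V_1+(p-1)|\nabla U|^p\Big(g'-1+\frac{g''}{g'}\Big)(U)\Big].
\]
For $g_+$ we have $g'=1-\eta$ and $g'-1+g''/g'\le0$. So the right-hand side is at most $V_1-c\,\eta(U)\le V_2$, where $c=c(p)$. For $g_-$ it is likewise at least $V_1+c\,\eta(U)\ge V_2$.
\end{proof}

\begin{proposition}\label{prop:transfer}
Consider two subcritical operators, with sets of positive solutions $\C_1$ and $\C_2$. For each $u\in\C_1$ there is exactly one $Tu\in\C_2$ with $Tu\sim u$. The map $T:\C_1\to\C_2$ is a homeomorphism and an order isomorphism, and $C^{-1}u\le Tu\le Cu$ with $C$ independent of $u$.
\end{proposition}

\begin{proof}
Uniqueness follows from Lemmas~\ref{lem:dich} and~\ref{lem:comp}. By homogeneity, we may assume that $u(0)=1$. Then $|\log u|\le K|x|$ for $|x|\ge R_0+1$, with $K$ independent of $u$. Let $R_1$ and $G_\pm$ be given by Lemma~\ref{lem:barrier}.

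For $R>R_1$, let $v_R$ solve the second equation in $B_R$ with boundary values $u$. Put $t_0=\max_{\partial B_{R_1}}u\le C$ and $t_R=\max_{\partial B_{R_1}}v_R$. By (F3),
\begin{equation}\label{sandwich}
G_-(u)-t_0\le v_R\le G_+(u)+t_R\qquad\text{in }B_R\setminus B_{R_1}.
\end{equation}
We claim that $t_R\le C$ for all large $R$, uniformly in $u$. Otherwise, there are normalized solutions $u_k$ and radii $R_k\to\infty$ for which the corresponding maxima $t_k$ tend to infinity. The functions $u_k$ are locally uniformly bounded. By (F1) and \eqref{sandwich}, the solutions $v_{R_k}/t_k$ subconverge to an element of $\C_2$ which is at most $1$ outside $B_{R_1}$. This contradicts Lemma~\ref{lem:dich}.

Since $u$ is unbounded, the lower bound in \eqref{sandwich} keeps $v_R$ away from zero at some fixed point. So $v_R$ subconverges to a function $v\in\C_2$ satisfying
\begin{equation}\label{sandwich2}
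G_-(u)-C\le v\le G_+(u)+C\qquad\text{in }\Rn\setminus B_{R_1}.
\end{equation}
Thus $v\sim u$, and $Tu=v$. On $\partial B_{R_1}$ we have $v_R\le C$ and $u\ge c$. Comparing $v_R$ with a multiple of $G_+(u)$ gives $v\le Cu$ outside $B_{R_1}$. By Harnack's inequality, the same holds inside.

The bounds \eqref{sandwich2} are uniform in $u$, and are preserved under locally uniform limits. Hence (F1) and uniqueness show that $T$ is continuous. If $u_1\le u_2$, then $Tu_1\preceq Tu_2$, and so $Tu_1\le Tu_2$ by Lemma~\ref{lem:comp}. Interchanging the two operators produces the inverse of $T$, which has the same properties.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

In the critical case, (F2) and Lemma~\ref{lem:dich} show that $\C$ consists of the multiples of one bounded function. Its trace is zero.

From now on, let $Q_{A,p,V}$ be subcritical. The model operator is subcritical as well. Proposition~\ref{prop:transfer} provides a map $T:\C_0\to\C$, which preserves traces because $Tu\sim u$. Therefore, assertions 1--3 follow from Corollary~\ref{cor:model}. It remains to prove assertions 4 and 5.

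\subsection{The relative Fatou theorem}

Let $\xi\in\supp\mu$. Then $h_\mu(t\xi)\to\infty$ as $t\to\infty$. So the model solution $u$ with trace $\mu$ tends to infinity along this ray, and $Tu/u\to1$ along it. Corollary~\ref{cor:model} now gives $u_\mu(t\xi)^\kappa/h_\mu(t\xi)\to1$.

Since $\xi\cdot\eta=1-|\xi-\eta|^2/2$ for $\xi,\eta\in\Sp$, we have
\[
e^{-\kappa t}h_\mu(t\xi)=\int_0^\infty\mu\big(B_s(\xi)\big)\,\kappa ts\,e^{-\kappa ts^2/2}\dd s,
\]
and the same formula holds for $\nu$. Fix $s_0>0$. In both formulas the range $s>s_0$ contributes $O(e^{-\kappa ts_0^2/2})$. This is negligible compared with $e^{-\kappa t}h_\mu(t\xi)$, because $\mu(B_{s_0/2}(\xi))>0$. By the Besicovitch differentiation theorem, $\nu(B_s(\xi))/\mu(B_s(\xi))$ tends to the finite limit $\dd\nu/\dd\mu(\xi)$ as $s\to0$, for $\mu$-a.e.\ $\xi$. For such $\xi\in\supp\mu$ we conclude that
\[
h_\nu(t\xi)/h_\mu(t\xi)\longrightarrow\frac{\dd\nu}{\dd\mu}(\xi).
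\]
If this limit is zero, we use assertion 3. If it is positive, then $\xi\in\supp\nu$, and we apply the preceding paragraph to both measures. This proves assertion 4. \qed

\subsection{Limits of Green quotients}

Recall that a positive solution $G_y$ in $\Rn\setminus\{y\}$ has \emph{minimal growth at infinity} if the following holds. For every smooth compact set $F$ containing $y$ in its interior, $G_y$ lies below every positive continuous supersolution in $\Rn\setminus F$ which dominates it on $\partial F$. Such solutions exist by \cite[Theorem 5.7]{PP}.

Let $e^{\gamma(|x|)}$ be the radial decreasing solution of the model equation in $\{|x|>1\}$ obtained by minimizing the energy with boundary value $1$. It tends to zero at infinity. The function $z=|\gamma'|^{p-1}$ is nonnegative, is bounded on $[2,\infty)$ by (F4), and satisfies
\[
z'=(p-1)(z^{p'}-1)-\frac{n-1}rz .
\]
If $z<1$ somewhere, then $z$ would later become negative. If $z\ge1+\e$ at a sufficiently large radius, then $z$ would be unbounded. Hence $\gamma'(r)\to-1$ as $r\to\infty$.

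For large $|y|$ put
\[
u^y(x):=e^{\gamma(|x-y|)-\gamma(|y|)},\qquad |x-y|\ge2 .
\]
Then $|\log u^y|\le K|x|$ with $K$ independent of $y$. Moreover, $u^y\to e^{\xi\cdot x}$ locally uniformly as $|y|\to\infty$ and $\hat y\to\xi$. Apply Lemma~\ref{lem:barrier} with $V_1=p-1$ and $V_2=V$, and let $F=\overline B_{R_1}\cup\overline B_2(y)$. By Harnack's inequality, we can normalize $G_y$ so that $u^y\le G_y\le Cu^y$ on $\partial B_2(y)$, with $C$ independent of $y$. Set $t_y=\max_{\partial B_{R_1}}G_y$. Then
\[
G_-(u^y)-C\le G_y\le C\,G_+(u^y)+t_y\qquad\text{in }\Rn\setminus F .
\]
The upper bound follows from minimal growth. The lower bound follows from (F3), since its left-hand side is negative on $\partial B_{R_1}$ and near infinity.

As in the proof of Proposition~\ref{prop:transfer}, $t_y$ stays bounded, for otherwise $G_y/t_y$ would subconverge to a bounded positive solution in $\Rn$. The lower bound keeps $G_y$ away from zero at some fixed point. So every sequence with $|y|\to\infty$ and $\hat y\to\xi$ has a subsequence along which $G_y$ converges to some $v\in\C$ with $v\le Ce^{\xi\cdot x}+C$. The trace of $v$ is nonzero and is at most a multiple of $\delta_\xi$. By assertion 1, $v$ is a multiple of $u_{\delta_\xi}$. This proves assertion 5, and completes the proof of the Main Theorem. \qed

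\end{document}
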